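\documentclass[lettersize,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newcommand{\F}{\mathbb F}
\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\epsBP}{\epsilon_{\mathrm{BP}}}
\newcommand{\epsMAP}{\epsilon_{\mathrm{MAP}}}
\newcommand{\PBP}{P_{\mathrm{BP}}}
\newcommand{\wex}{w_{\mathrm{ex}}}
\newcommand{\hb}{\mathsf h}
\newcommand{\1}{\mathbf 1}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Limits of Iterative Erasure Decoding of Random Regular LDPC Codes
over Arbitrary Graphical Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
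\maketitle

\begin{abstract}
We study iterative decoding on the binary erasure channel when the
representation of the code may be chosen freely. It may contain redundant
checks of any weight, hidden variables over any finite alphabets, and
nonlinear constraints. Message passing on such a graph is a monotone circuit
in the unerased symbols, and we prove limits for all such circuits. For random
regular low-density parity-check (LDPC) codes of length $n$, every error-free
monotone decoder of size $e^{o(n)}$ leaves, up to $o(n)$, at least as many bits
unrecovered as peeling on the original Tanner graph. Consequently, no
representation of subexponential size raises the belief-propagation threshold,
even when the decoder may also guess $o(n)$ bits. We also show that, for an
arbitrary binary linear code and any fixed erasure probability, a monotone
decoder that recovers a constant fraction of the erased bits has size
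exponential in the dual distance.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A linear code on the binary erasure channel (BEC) has two familiar decoders.
Maximum-likelihood (ML) decoding solves a linear system for the erased symbols,
and its performance depends only on the code. Belief propagation (BP), which on
this channel is the peeling decoder, uses one parity check at a time, and its
performance depends on the graph that represents the code~\cite{Di,RU}. For
regular low-density parity-check (LDPC) codes the two thresholds differ. For
the $(3,6)$ ensemble they are about $0.429$ and $0.488$.

It is therefore natural to keep the code and look for a better graph. One can
add redundant checks, as in the work on stopping redundancy and ML
redundancy~\cite{SV,HS,YSBK}. One can introduce hidden variables, as in normal
realizations and generalized parity-check matrices~\cite{Forney,YCF,HC}. One
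can also merge checks into larger constraints, or guess a few bits when peeling
stalls~\cite{PF,MMU}. These methods help at finite lengths. The asymptotic
question is whether any of them, or any other change of representation, can
move the threshold at a subexponential cost.

Zhu~\cite{Zhu} answered this question for redundant checks of small weight. For
a random $(\ell,r)$-regular code, adding all dual words of weight below an
explicit multiple of $\log n$ leaves the threshold unchanged. That paper leaves
open the order of the row weight needed for peeling to agree with ML decoding,
which it places between $\log n$ and $n$.

In this paper, we remove the restrictions on the representation altogether. The
methods above share two features. They never output a wrong bit, and they
recover no fewer bits when more symbols are received. More precisely, each is
computed by a circuit of AND and OR gates whose inputs are the statements
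``symbol $i$ was received as $a$.'' We call such a circuit a \emph{monotone
decoder}. Our main result is that, for a random regular LDPC code and every
$\epsilon>\epsBP$, no monotone decoder of size $e^{o(n)}$ improves on the bit
erasure rate of plain peeling. Thus the whole BP erasure curve, although it is
computed from one particular Tanner graph, is a limit for all representations
of the code of subexponential size. The row-weight question of~\cite{Zhu} is a
special case.

The proof rests on a second result, which applies to every code. A monotone
circuit that must tolerate a constant rate of erasures cannot separate two
$t$-wise independent distributions unless its size is exponential in $t$. This
holds for an arbitrarily small erasure rate. Hence a code without low-weight
dual words has no efficient message-passing erasure decoder on any graph.

The closest asymptotic results in coding theory, apart from~\cite{Zhu}, concern
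convex relaxations on the binary symmetric channel. Bazzi and Audah~\cite{BA}
give conditions under which redundant checks do not improve the
linear-programming threshold. Ghazi and Lee~\cite{GL} bound the error fraction
corrected by the Sherali--Adams and Lasserre hierarchies. The closest result on
monotone circuits is that of Cavalar et al.~\cite{CFMSY}, who use dual distance
to prove a $2^{n^{1/3-o(1)}}$ bound for recognizing spanning sets of columns.
Their argument, like the lifting theorem of~\cite{GGKS}, needs the accepted
inputs to be much sparser than the rejected ones. Here the two densities differ
by an arbitrarily small constant. Moreover, the largest published monotone
bound that we know for an explicit function is
$2^{n^{1/2-o(1)}}$~\cite{CKR}. We therefore prove the required circuit bound
from first principles.

Several ingredients come from earlier work. The gate-by-gate scheme is
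Razborov's approximation method~\cite{Razborov}. Bounded independence combined
with noise was studied in~\cite{HLV}. Removal lemmas for related product
graphs, with weaker bounds, appear in~\cite{FR,Lifshitz}. Our proof of such a
lemma follows the idea of entropy convexity at midpoints~\cite{OV,Samson}. The
counting in Lemma~\ref{lem:local} and the use of subcritical degree-two checks
in Lemma~\ref{lem:rigid} follow~\cite{Zhu}.

Section~\ref{sec:model} defines the decoders, and Section~\ref{sec:results}
states the results. Section~\ref{sec:proofs} proves them, and
Section~\ref{sec:remarks} discusses their scope. Supporting estimates are
proved in the appendix.

\section{Iterative decoding over arbitrary representations}
\label{sec:model}

Fix $3\le\ell<r$. Let $G_n$ be a uniformly random simple $(\ell,r)$-regular
Tanner graph with variable set $[n]$ and check set $F_n$, where
$|F_n|=m=\ell n/r$. Let $C_n$ be its code. For $J\subseteq F_n$, let $h_J$ be
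the sum over $\F_2$ of the checks in $J$. We write $N(\cdot)$ for neighborhoods
in $G_n$ and $\hb$ for the binary entropy function. Logarithms are natural.

Let $E_\epsilon$ contain each coordinate independently with probability
$\epsilon$, and let $R_0(E_\epsilon)$ be the set left erased by peeling on
$G_n$. Put
\[
 f_\epsilon(z):=\epsilon\bigl[1-(1-z)^{r-1}\bigr]^{\ell-1}.
\]
For $\epsilon>\epsBP$, let $x>0$ be the largest fixed point of $f_\epsilon$,
and set
\[
 y:=1-(1-x)^{r-1},\qquad \PBP(\epsilon):=\epsilon y^\ell=xy .
\]
We use the following standard facts~\cite{RU,MMU}. On $(\epsBP,1]$, the
function $\PBP$ is continuous, $f_\epsilon'(x)<1$, and
$|R_0(E_\epsilon)|/n\to\PBP(\epsilon)$ in probability. For $\epsilon<\epsBP$,
the limit is zero.

A \emph{partial word} is an element of $\{0,1,*\}^n$. We write $z\preceq z'$ if
$z_i\in\{*,z_i'\}$ for every $i$. A \emph{monotone circuit} has as inputs the
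constants $0,1$ and the $2n$ indicators $[z_i=a]$, $a\in\{0,1\}$. Its gates are
ANDs and ORs of fan-in two, and its \emph{size} is its number of nodes. The
value of each node is nondecreasing with respect to $\preceq$. Equivalently,
such a circuit is an ordinary Boolean circuit evaluated in three-valued
logic~\cite{IKLLMS}.

A \emph{monotone decoder} $\mathsf D$ for a code $C$ is a monotone circuit with
outputs $o_{v,a}$, for $v\in[n]$ and $a\in\{0,1\}$, such that
\begin{equation}
 o_{v,a}(c)=0\qquad\text{for every }c\in C\text{ with }c_v\ne a .
 \label{eq:sound}
\end{equation}
By monotonicity, if $z\preceq c\in C$ and $o_{v,a}(z)=1$, then $c_v=a$. In that
case we say that $\mathsf D$ \emph{recovers} $v$. Let $\Res(\mathsf D)$ be the
set of unrecovered coordinates. The transmitted codeword is always uniform on
$C$. The decoder may depend arbitrarily on $C$ and on $\epsilon$.

A \emph{representation} of $C$ consists of variables with finite alphabets,
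including $n$ binary code variables, and of constraints, each given by a list
of allowed tuples. We require only that every codeword extend to an assignment
satisfying all constraints. Its size is the total length of the lists and
alphabets.

Message passing on a representation first eliminates the values contradicted by
the channel. It then eliminates a value of a variable whenever, in some
constraint on that variable, every allowed tuple using the value contains an
eliminated value. A bit is recovered when one of its two values is eliminated.
By induction, every zero in a sum-product message corresponds to an eliminated
value. This rule therefore recovers every bit whose BP belief becomes a point
mass, under any schedule.

A decoder \emph{with $g$ guesses} may also choose at most $g$ positions and run
message passing for each assignment to them. It discards the runs that
eliminate all values of some variable, and recovers the bits that all remaining
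runs recover with the same value. The next observation is the usual translation
of local consistency into monotone computation~\cite{FV}.

\begin{proposition}
\label{prop:simulation}
Message passing on a representation of size $S$ is computed by a monotone
decoder of size $O(S^2)$. With $g\le n/2$ guesses, size
$O(2^ge^{n\hb(g/n)}S^2)$ suffices. Peeling with a parity-check matrix having
$M\ge1$ rows is simulated by a representation of size $O(Mn)$.
\end{proposition}

\begin{proof}
There are at most $S$ rounds of elimination. One round uses an OR for each
tuple, an AND for each value in each constraint, and an OR for each value, for
a total of $O(S)$ gates. The values in an extension of the transmitted codeword
are never eliminated, which gives \eqref{eq:sound}. With guesses, let $o_{v,a}$
state that, for some set of positions, every assignment leads to a
contradiction or to the elimination of $1-a$ at $v$. The correct assignment
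does neither when $c_v\neq a$. Finally, replace each row of a matrix by a chain
of three-variable checks whose hidden bits are the partial sums.
\end{proof}

For size bounds $S_\bullet=(S_n)$, let $\epsilon_{\mathrm{mon}}(S_\bullet)$ be
the supremum of the $\epsilon$ for which there are monotone decoders
$\mathsf D_n$ for $C_n$, of size at most $S_n$, with
$|\Res(\mathsf D_n)|/n\to0$ in probability. A decoder, representation, or
parity-check matrix is \emph{ML-exact} if it recovers all bits whenever the
erasure set is uniquely decodable. As in~\cite{Zhu}, $\wex(C)$ is the least
possible maximum row weight of an ML-exact parity-check matrix.

\section{Main results}
\label{sec:results}

Our first theorem states that peeling on the original graph is asymptotically
optimal among monotone decoders of subexponential size.

\begin{theorem}
\label{thm:main}
Fix $3\le\ell<r$, $\epsilon\in(\epsBP,1]$, and $\gamma>0$. There is $\kappa>0$
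such that the following holds with probability $1-o(1)$ over $G_n$. Every
monotone decoder $\mathsf D$ for $C_n$ of size at most $e^{\kappa n}$
satisfies, on the BEC with erasure probability $\epsilon$,
\[
 \Prob\bigl\{|\Res(\mathsf D)|\ge(\PBP(\epsilon)-\gamma)n\bigr\}\ge1-o(1).
\]
This probability is over the codeword and the erasures, and the $o(1)$ term
does not depend on $\mathsf D$.
\end{theorem}

\begin{corollary}
\label{cor:threshold}
Fix $3\le\ell<r$.
\begin{enumerate}
\item If $n^3\le S_n=e^{o(n)}$, then $\epsilon_{\mathrm{mon}}(S_\bullet)=\epsBP$.
In particular, no representations of size $e^{o(n)}$ have a threshold above
$\epsBP$, even with $o(n)$ guesses.
\item With probability $1-o(1)$, every ML-exact monotone decoder and every
ML-exact representation for $C_n$ has size $e^{\Omega(n)}$. In particular,
$\wex(C_n)=\Theta(n)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Peeling on $G_n$ has size $O(n^2)$, so the first part follows from
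Theorem~\ref{thm:main} and Proposition~\ref{prop:simulation}.

For the second part, fix $\epsilon$ strictly between $\epsBP$ and the MAP
threshold $\epsMAP$. Then $E_\epsilon$ is uniquely decodable with probability
$1-o(1)$~\cite[Lemma~IV.7]{Zhu}. Hence, for all but an $o(1)$ fraction of the
graphs, an ML-exact decoder has empty residual with probability $1-o(1)$.
Theorem~\ref{thm:main} and Proposition~\ref{prop:simulation} give the size
bounds. A matrix with row weights at most $W\le n/2$ has at most
$e^{n\hb(W/n)}$ distinct rows, so ML-exactness forces $W=\Omega(n)$.
\end{proof}

A law on $\{0,1\}^n$ is \emph{$t$-wise independent} if every set of at most $t$
coordinates is uniformly distributed. Theorem~\ref{thm:main} will be reduced to
the following statement.

\begin{theorem}
\label{thm:independence}
For every $\epsilon\in(0,1]$ there are $K,\kappa>0$ with the following
property. Let $\nu_0,\nu_1$ be $t$-wise independent laws on $\{0,1\}^n$. Let
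$z$ be a sample from $\nu_0$ sent through the BEC with erasure probability
$\epsilon$, and let $c$ be a sample from $\nu_1$. Then every monotone circuit
$\mathsf F$ of size $S$ satisfies
\[
 \Prob\{\mathsf F(z)=1\}\le\Prob\{\mathsf F(c)=1\}+KSe^{-\kappa t}.
\]
\end{theorem}

\begin{corollary}
\label{cor:dual}
Let $C$ be any binary linear code with dual distance $d^\perp\ge2$. On the BEC
with erasure probability $\epsilon$, a monotone decoder of size $S$ recovers a
given bit, conditionally on that bit being erased, with probability at most
$KSe^{-\kappa(d^\perp-2)}$.
\end{corollary}

\begin{proof}
Given $c_v$, the other bits of a uniform codeword are $(d^\perp-2)$-wise
independent. Apply Theorem~\ref{thm:independence} to $o_{v,a}$ with coordinate
$v$ erased, taking $\nu_0$ and $\nu_1$ to be the laws given $c_v=a$ and
$c_v\ne a$.
\end{proof}

For example, Reed--Muller codes of fixed rate achieve the capacity of the
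BEC~\cite{KKMPSU} and have dual distance $n^{1/2-o(1)}$. Any representations on
which message passing gives them a positive threshold must have size
$\exp(n^{1/2-o(1)})$. For codes with linear dual distance, such as random
linear codes, the size must be $e^{\Omega(n)}$.

\section{Proofs of the main results}
\label{sec:proofs}

Section~\ref{sec:circuits} proves Theorem~\ref{thm:independence}. It cannot be
applied directly to $C_n$, which has dual words of weight $r$.
Section~\ref{sec:coordinates} shows that, once the peeling residual is erased,
the remaining bits are local functions of a set of coordinates that is
$\Omega(n)$-wise independent. Section~\ref{sec:combine} combines the two
statements.

\subsection{Monotone circuits under bounded independence}
\label{sec:circuits}

Fix $\theta\in(0,1/4]$. All constants in this subsection depend only on
$\theta$. Let $c$ be uniform on $\{0,1\}^n$, and let $U_1,\ldots,U_n$ be
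independent and uniform on $[0,1]$. Let $c^{(\alpha)}$ be $c$ with the
coordinates satisfying $U_i\le\alpha$ erased. We treat two cases at once. For
$s\in[0,1]$, put
\[
 Z^s:=c^{(s\theta)}\quad\text{in the first case},\qquad
 Z^s:=c^{((2-s)\theta)}\quad\text{in the second case}.
\]
For constants $0<\eta<\zeta\le1/2$ chosen below, write
\[
 Y:=Z^0,\qquad Z:=Z^\eta,\qquad V:=Z^\zeta,\qquad X:=Z^1=c^{(\theta)}.
\]
In both cases $Y,Z,V,X$ is a Markov chain with independent coordinates. The
symbols $\Prob$, $\E$, and $\|\cdot\|_p$ refer to this product model.

A function has \emph{degree at most $k$} if it is a sum of functions, each
depending on at most $k$ coordinates. Let $\Pi_k$ be the orthogonal projection
onto these functions. It commutes with conditional expectation given any $Z^s$.
We use two standard facts.

First, let $s\ne s'$. The support of $(Z^s_i,Z^{s'}_i)$ is a connected
bipartite graph, so this pair has maximal correlation $\rho_0<1$. For every
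function $g$ of $Z^s$ and $k\le k'\le\infty$, we then have~\cite{Mossel}
\begin{equation}
 \bigl\|(\Pi_{k'}-\Pi_k)\,\E[g\mid Z^{s'}]\bigr\|_2
 \le\rho_0^k\,\|\Pi_{k'}g\|_2 .
 \label{eq:decay}
\end{equation}
Second, let $g$ be a function of $Z^s$ of degree at most $k$, and let $\lambda$
be the smallest atom of $Z^s_i$. For $p\ge2$,
hypercontractivity~\cite[Theorem~10.21]{OD} gives
\begin{equation}
 \|g\|_p\le\Lambda_p^k\|g\|_2,\qquad
 \Lambda_p:=\sqrt{p-1}\,\lambda^{1/p-1/2}.
 \label{eq:hyper}
\end{equation}

Let $\nu$ be a law for $Y$ under which every set of at most $t$ coordinates has
the same law as in the product model. Let $w=w(Y)$ be its density. Then
\begin{equation}
 \E[wg]=\E g\qquad\text{whenever $g$ has degree at most $t$}.
 \label{eq:moments}
\end{equation}
For a set $B$ of values of $Y$, we abbreviate $\1_B(Y)$ to $\1_B$. Set
\[
 \sigma:=\theta/640,\qquad j:=\lceil8/\sigma\rceil .
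\]
The next three lemmas are proved in Appendix~\ref{app:product}. The first is a
removal lemma. It is important that its exponent does not depend on $\eta$.

\begin{lemma}
\label{lem:removal}
If $\Prob\{X\in A,\ Z\in D\}\le\tau$, then there are $A_0\subseteq A$ and
$D_0\subseteq D$ such that
\[
 \Prob\{X\in A_0\}+\Prob\{Z\in D_0\}\le\tau^{10\sigma},\qquad
 \Prob\{X\in A\setminus A_0,\ Z\in D\setminus D_0\}=0 .
\]
\end{lemma}

\begin{lemma}
\label{lem:smoothing}
The constants $\eta$ and $\zeta$ can be chosen so that, for every set $A$ and
every function $g$,
\begin{align}
 \E\bigl[\Prob\{X\in A\mid V\}^2\bigm|Z\bigr]
   &\le\Prob\{X\in A\mid Z\}^{2-2\sigma},\label{eq:smooth-a}\\
 \E\bigl[\E[g(V)\mid Z]^{2j}\bigm|Y\bigr]
   &\le\E\bigl[g(V)^2\bigm|Y\bigr]^j.\label{eq:smooth-b}
\end{align}
\end{lemma}

Fix such $\eta$ and $\zeta$.

\begin{lemma}
\label{lem:density}
There are constants $\Lambda<\infty$ and $\rho<1$ with the following property.
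Let $1\le jk\le d\le t/6$ and $s\in\{\eta,\zeta\}$. For any set $B$, put
$\beta_s:=\Pi_d\,\E[w\1_B\mid Z^s]$. Then $\|\beta_s\|_2\le1$. Moreover, if $g$
is a function of $Z^s$ of degree at most $k$ with $\|g\|_2\le1$, then
\[
 \|g^i\beta_s\|_2\le\E[w\1_Bg^{2i}]^{1/2}+\Lambda^k\rho^d,\qquad 1\le i\le j .
\]
\end{lemma}

For integer constants $K_1\ge1$ and $K_2\ge jK_1$, set
\[
 L:=\lfloor t/(6K_2)\rfloor,\qquad k:=K_1L,\qquad d:=K_2L,\qquad
 \delta:=e^{-L}.
\]
For a function $a$ with $|a|\le1$, write
\[
 u_a:=\E[a(X)\mid V],\qquad \tilde u_a:=\Pi_ku_a .
\]
Using \eqref{eq:decay}, choose first $K_1$ and then $K_2$ so large that
\begin{equation}
 \|u_a-\tilde u_a\|_2\le\delta^4,\qquad \Lambda^k\rho^d\le\delta^{j+3}.
 \label{eq:parameters}
\end{equation}
For a set $A$ of values of $X$ and a set $B$ of values of $Y$, define
\[
 \mathcal N(A,B):=\max_{|a|\le\1_A}\E\bigl[w\1_B\tilde u_a^2\bigr]^{1/2}.
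\]
This quantity measures the extent to which, as seen by polynomials of low
degree, the event $X\in A$ can occur when $Y$ is drawn from $\nu$ and lies in
$B$. It will be small at the inputs of a circuit, and it will at most double at
each gate. The main step shows that the doubling can be undone by deleting
exponentially small sets.

\begin{lemma}
\label{lem:reset}
Let $t$ be sufficiently large. If $\mathcal N(A,B)\le2\delta$, then there are
$A'\subseteq A$ and $B'\subseteq B$ such that
\[
 \Prob\{X\in A\setminus A'\}\le\delta^\sigma,\qquad
 \nu(B\setminus B')\le4\delta^\sigma,\qquad
 \mathcal N(A',B')\le\delta .
\]
\end{lemma}

\begin{proof}
Put
\[
 \varphi:=\Prob\{X\in A\mid Z\},\qquad
 \tilde\varphi:=\Pi_k\varphi=\E[\tilde u_{\1_A}\mid Z].
\]
By \eqref{eq:parameters}, $\|\varphi-\tilde\varphi\|_2\le\delta^4$. Let
$\tau:=\delta^{1-\sigma}$, and let $D$ be the set of values of $Z$ at which
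$\varphi<\tau$. Then $\Prob\{X\in A,\ Z\in D\}\le\tau$. Take $A_0$ and $D_0$
from Lemma~\ref{lem:removal}, and define
\[
 A':=A\setminus A_0,\qquad
 B':=\bigl\{y\in B:\E[\tilde u_{\1_A}^2\mid Y=y]\le\delta^{2-\sigma}\bigr\}.
\]
The first assertion holds because $\tau^{10\sigma}\le\delta^\sigma$. The second
follows from Markov's inequality under $\nu$. Let $\beta_\eta$ and
$\beta_\zeta$ be the functions of Lemma~\ref{lem:density} for the set $B'$. The
Markov property gives $\beta_\zeta=\E[\beta_\eta\mid V]$.

We first show that $\beta_\eta$ is negligible outside $D$. By
\eqref{eq:smooth-b}, applied at each $y\in B'$,
\[
 \E[w\1_{B'}\tilde\varphi^{2j}]\le\delta^{(2-\sigma)j}.
\]
Lemma~\ref{lem:density} and \eqref{eq:parameters} then give
\[
 \|\tilde\varphi^j\beta_\eta\|_2\le\delta^{(1-\sigma/2)j}+\delta^{j+3}.
\]
Outside $D$, either $|\tilde\varphi|\ge\tau/2$ or
$|\varphi-\tilde\varphi|\ge\tau/2$. Hence
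\begin{align}
 \E\bigl[|\beta_\eta|\1\{Z\notin D\}\bigr]
 &\le(2/\tau)^j\|\tilde\varphi^j\beta_\eta\|_2
    +(2/\tau)\|\varphi-\tilde\varphi\|_2\notag\\
 &\le2^j\delta^{\sigma j/2}+2^j\delta^3+2\delta^3=O(\delta^3).
 \label{eq:outside}
\end{align}

Now fix $a$ with $|a|\le\1_{A'}$, and write $u=u_a$ and $\tilde u=\tilde u_a$.
Since $\tilde u^2$ is a function of $V$ of degree at most $2k\le d$,
\[
 \E[w\1_{B'}\tilde u^2]=\E[\beta_\zeta\tilde u^2].
\]
By \eqref{eq:moments}, $\E[w\tilde u^2]\le1$, so Lemma~\ref{lem:density} gives
$\|\tilde u\beta_\zeta\|_2\le2$. Also $\|u\beta_\zeta\|_2\le1$, because
$|u|\le1$. Therefore
\[
 \bigl|\E[\beta_\zeta(\tilde u^2-u^2)]\bigr|
 \le\|\tilde u-u\|_2\,\|(\tilde u+u)\beta_\zeta\|_2\le3\delta^4 .
\]
With $\psi:=\E[u^2\mid Z]$, we have
$\E[\beta_\zeta u^2]=\E[\beta_\eta\psi]$. By \eqref{eq:smooth-a},
\[
 0\le\psi\le\Prob\{X\in A'\mid Z\}^{2-2\sigma}.
\]
Thus $\psi=0$ on $D\setminus D_0$, $\psi\le\tau^{2-2\sigma}$ on $D_0$, and
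$\psi\le1$ everywhere. The contribution of $D_0$ to $\E[\beta_\eta\psi]$ is at
most
\[
 \tau^{2-2\sigma}\|\beta_\eta\|_2\,\Prob\{Z\in D_0\}^{1/2}
 \le\tau^{2+3\sigma}\le\delta^{2+\sigma/2}.
\]
Together with \eqref{eq:outside}, this gives
\[
 \E[w\1_{B'}\tilde u^2]\le\delta^{2+\sigma/2}+O(\delta^3)\le\delta^2
\]
for all sufficiently large $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:independence}]
Put $\theta:=\min\{\epsilon/2,1/4\}$. By monotonicity we may replace the
erasure probability by $2\theta$. By increasing $K$ we may assume that $t$ is
large.

In the first case, $X\preceq Y$. For each node of $\mathsf F$, let $A$ be the
set of values of $X$ on which the node is $1$, and let $B$ be the set of values
of $Y$ on which it is $0$. In the second case, $Y\preceq X$, and we exchange
$0$ and $1$ in this definition. In both cases $\Prob\{X\in A,\ Y\in B\}=0$. The
pair $(A,B)$ at a gate is obtained from the pairs at its two predecessors as
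\begin{equation}
 (A_1\cup A_2,\ B_1\cap B_2)\qquad\text{or}\qquad(A_1\cap A_2,\ B_1\cup B_2).
 \label{eq:gates}
\end{equation}

We assign to each node a pair $(\hat A,\hat B)$ with
$\mathcal N(\hat A,\hat B)\le\delta$. At an input node we take the true pair.
There $\1_B$ depends on at most one coordinate, and $\1_Bu_a=0$ whenever
$|a|\le\1_A$. Hence \eqref{eq:moments} and \eqref{eq:parameters} give
\[
 \E[w\1_B\tilde u_a^2]=\E[\1_B(\tilde u_a-u_a)^2]\le\delta^8 .
\]
At a gate, we apply its operation in \eqref{eq:gates} to the pairs assigned to
its predecessors. The result has $\mathcal N\le2\delta$. For the first
operation, split $a$ into parts supported on $\hat A_1$ and on
$\hat A_2\setminus\hat A_1$. For the second, use
$\1_{\hat B_1\cup\hat B_2}\le\1_{\hat B_1}+\1_{\hat B_2}$. We then apply
Lemma~\ref{lem:reset}.

By induction, a point of $A\setminus\hat A$ or of $B\setminus\hat B$ was
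deleted at some gate. At the output node we therefore have
\[
 \Prob\{X\in A\setminus\hat A\}\le S\delta^\sigma,\qquad
 \nu(B\setminus\hat B)\le4S\delta^\sigma .
\]
Let $p:=\Prob\{X\in\hat A\}$, $q:=1-\nu(\hat B)$, and
$\tilde u:=\tilde u_{\1_{\hat A}}$. By \eqref{eq:moments}, $\E[w\tilde u]=p$ and
$\E[w\tilde u^2]\le p$. Splitting the first expectation according to $\hat B$
and using Cauchy--Schwarz gives $p\le\delta+\sqrt{pq}$. Thus $p\le q+2\delta$,
and
\begin{equation}
 \Prob\{X\in A\}\le1-\nu(B)+7S\delta^\sigma .
 \label{eq:output}
\end{equation}

Apply \eqref{eq:output} in the first case with $\nu=\nu_1$, and in the second
case with $\nu$ the law of $z$. With $c$ now denoting the sample from $\nu_1$,
we obtain
\[
 \Prob\{\mathsf F(z)=1\}
 \le\Prob\{\mathsf F(X)=1\}+7S\delta^\sigma
 \le\Prob\{\mathsf F(c)=1\}+14S\delta^\sigma .
\]
Since $\delta=e^{-\lfloor t/(6K_2)\rfloor}$, this proves the theorem.
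\end{proof}

\subsection{Independent coordinates outside the peeling residual}
\label{sec:coordinates}

Fix $\epsilon_0\in(\epsBP,1)$, and write
\[
 R:=R_0(E_{\epsilon_0}),\qquad F_R:=N(R),\qquad F_0:=F_n\setminus F_R .
\]
Probabilities in the next three lemmas are over $G_n$ and $E_{\epsilon_0}$.
Their proofs are in Appendix~\ref{app:graph}.

\begin{lemma}
\label{lem:local}
For every $\delta_0>0$ there is $\delta_1>0$ such that, with probability
$1-o(1)$, every $h\in C_n^\perp$ with $\wt(h)\le\delta_1n$ equals $h_J$ for
some $J$ with $|J|\le\delta_0n$.
\end{lemma}

\begin{lemma}
\label{lem:rigid}
There is $\delta_0>0$ with the following property. Let $F_2$ be the union of
all $J\subseteq F_R$ with $|J|\le\delta_0n$ and $|\supp(h_J)\cap R|\le1$. Then
$|F_2|\le n^{2/3}$ with probability $1-o(1)$.
\end{lemma}

The third lemma concerns a dual form of peeling on the checks in $F_0$. In each
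round, remove simultaneously every remaining check that has a neighbor
belonging to no other remaining check. Choose one such neighbor as the
\emph{pivot} of the removed check.

\begin{lemma}
\label{lem:dualpeel}
For every $\xi>0$ there is $T$ such that, with probability $1-o(1)$, at most
$\xi n$ checks of $F_0$ remain after $T$ rounds.
\end{lemma}

\begin{proposition}
\label{prop:coordinates}
There are an integer $b\ge2$ and a constant $\delta_*>0$ such that the
following holds with probability $1-o(1)$. There are disjoint sets
$P,I\subseteq[n]\setminus R$, sets $L_i\subseteq P\cup I$ for $i\notin R$, and a
set $R^*\subseteq R$ with $|R\setminus R^*|\le rn^{2/3}$, with two properties.
\begin{enumerate}
\item For all $c\in C_n$ and $i\notin R$, we have $c_i=\sum_{u\in L_i}c_u$.
Each $L_i$ has at most $b$ elements, and each $u$ lies in at most $b$ of these
sets.
\item If $c$ is uniform on $C_n$ and $v\in R^*$, then, conditionally on $c_P$,
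the bits $c_{I\cup\{v\}}$ are $(\lfloor\delta_*n\rfloor+1)$-wise independent.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\delta_0$ from Lemma~\ref{lem:rigid} and then $\delta_1$ from
Lemma~\ref{lem:local}. Take $T$ from Lemma~\ref{lem:dualpeel} with
$\xi=\delta_1/(4r)$, and assume that the three conclusions hold. Let $F_1$ be
the set of checks of $F_0$ that remain after $T$ rounds. Let $I_0$ be the set
of variables outside $R$ that are not pivots.

A pivot lies in no other check present at the start of its round. Hence the
pivots are distinct, and $N(F_1)\subseteq I_0$. Moreover, every other neighbor
of a removed check belongs to $I_0$ or is a pivot of a later round. Back
substitution therefore expresses each pivot $i$ as the sum of a set
$L_i\subseteq I_0$ of variables within distance $2T$ of $i$. This uses only
checks in $F_0\setminus F_1$. For $i\in I_0$, put $L_i:=\{i\}$. The first
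property then holds with a constant $b=b(\ell,r,T)$. Define
\[
 P:=N(F_1)\cup\bigcup_{i\in N(F_2)\setminus R}L_i,\qquad
 I:=I_0\setminus P,\qquad R^*:=R\setminus N(F_2),
\]
and set $\delta_*:=\delta_1/3$. For large $n$, we have $|P|\le\delta_1n/2$.

Fix $v\in R^*$. Let $h$ be a dual word supported in $P\cup I\cup\{v\}$, with at
most $\lfloor\delta_*n\rfloor+1$ nonzero entries outside $P$. By duality, the
second property follows if every such $h$ is supported in $P$.

Since $\wt(h)\le\delta_1n$, we can write $h=h_J$ with $|J|\le\delta_0n$. Put
$J_R:=J\cap F_R$. The checks of $F_0$ avoid $R$, so
$\supp(h_{J_R})\cap R\subseteq\{v\}$. Hence $J_R\subseteq F_2$. Since
$v\notin N(F_2)$, the word $h_{J_R}$ is supported in $N(F_2)\setminus R$, and
$h$ is supported in $I_0$.

Substituting $L_i$ for each $i\in\supp(h_{J_R})$ shows that $h_{J_R}$ is a word
supported in $P$ plus a sum of checks in $F_0\setminus F_1$. The checks of
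$F_1$ are also supported in $P$. Thus
\[
 h=h'+h_{J'},\qquad\supp(h')\subseteq P,\qquad J'\subseteq F_0\setminus F_1 .
\]
In particular, the support of $h_{J'}$ contains no pivot. If $J'$ were
nonempty, the pivot of one of its earliest removed checks would lie in exactly
one check of $J'$, and hence in that support. Therefore $J'=\varnothing$ and
$h=h'$.
\end{proof}

\subsection{The main proof}
\label{sec:combine}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\epsilon_0\in(\epsBP,\epsilon)$ with
$\PBP(\epsilon_0)>\PBP(\epsilon)-\gamma/2$. Write
\[
 E_\epsilon=E_{\epsilon_0}\cup E',
\]
where $E'$ is an independent erasure set of density
$\epsilon':=(\epsilon-\epsilon_0)/(1-\epsilon_0)$. Call $(G_n,E_{\epsilon_0})$
\emph{good} if the conclusion of Proposition~\ref{prop:coordinates} holds and
$|R^*|\ge(\PBP(\epsilon)-\gamma)n$. This event has probability $1-o(1)$ and
does not involve the decoder. Fix a good pair and a monotone decoder
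$\mathsf D$ of size $S$.

We first transfer the extra erasures to $I$. For each pair $(i,u)$ with
$u\in L_i\cap I$, toss an independent coin with probability $\epsilon'/b$ of
heads. The events that $i$ has at least one head are independent and have
probability at most $\epsilon'$. The events that all coins of $u$ are heads are
independent and have probability at least $\epsilon_1:=(\epsilon'/b)^b$.
Enlarging the first set and thinning the second, we couple $E'$ with an erasure
set $\Theta\subseteq I$ of density $\epsilon_1$ so that
\begin{equation}
 L_i\cap\Theta\ne\varnothing\quad\Longrightarrow\quad i\in E'.
 \label{eq:coupling}
\end{equation}
This coupling is independent of the transmitted codeword $c$.

Condition on $c_P$. For $z\in\{0,1,*\}^I$, define a partial word $\Phi(z)$ of
length $n$ as follows. Its coordinate $i$ is erased if $i\in R$, or if $z_u=*$
for some $u\in L_i\cap I$. Otherwise it equals
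\[
 \sum_{u\in L_i\cap I}z_u+\sum_{u\in L_i\cap P}c_u .
\]
The indicators $[\Phi(z)_i=a]$ are computed by $O(bn)$ monotone gates, using
\[
 [z_u+z_{u'}=a]=\bigl([z_u=0]\wedge[z_{u'}=a]\bigr)\vee
 \bigl([z_u=1]\wedge[z_{u'}=1-a]\bigr).
\]
Let $z$ be $c_I$ with the coordinates in $\Theta$ erased. Since
$R\subseteq E_{\epsilon_0}$, \eqref{eq:coupling} shows that the received word
is $\preceq\Phi(z)$.

Fix $v\in R^*$ and $a\in\{0,1\}$, and put $\mathsf F:=o_{v,a}\circ\Phi$. Let
$\nu_0$ and $\nu_1$ be the conditional laws of $c_I$ given $c_v=a$ and
$c_v\neq a$, respectively. By Proposition~\ref{prop:coordinates}, both are
$\lfloor\delta_*n\rfloor$-wise independent. Since $\Phi(c_I)\preceq c$,
condition \eqref{eq:sound} implies that $\mathsf F$ vanishes on the support of
$\nu_1$. On the other hand, if $c_v=a$ and $\mathsf D$ recovers $v$, then
$\mathsf F(z)=1$.

Let $K$ and $\kappa_1$ be the constants of Theorem~\ref{thm:independence} for
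erasure probability $\epsilon_1$. Averaging over $c_P$ and $c_v$, and summing
over $v$, we obtain
\[
 \Prob\{\mathsf D\text{ recovers some }v\in R^*\mid G_n,E_{\epsilon_0}\}
 \le nK\bigl(S+O(bn)\bigr)e^{-\kappa_1\lfloor\delta_*n\rfloor}.
\]
With $\kappa:=\kappa_1\delta_*/2$ and $S\le e^{\kappa n}$, this is $o(1)$,
uniformly in $\mathsf D$. Finally, by Markov's inequality, for all but an
$o(1)$ fraction of the graphs, the pair $(G_n,E_{\epsilon_0})$ is good with
conditional probability $1-o(1)$. This proves the theorem.
\end{proof}

\section{Concluding remarks}
\label{sec:remarks}

For random regular LDPC codes on the BEC, the gap between BP and ML decoding
survives every change of representation of subexponential size. Redundant
checks, hidden variables, nonlinear constraints, and sublinear guessing
together recover only $o(n)$ more bits than peeling. Since listing all
codewords gives an ML-exact representation of size $e^{O(n)}$, the exponential
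order in Corollary~\ref{cor:threshold} is the correct one.

Monotonicity cannot be dropped. Gaussian elimination reaches the ML threshold
in polynomial time, but its choice of pivots depends on which symbols are
\emph{missing}. Theorem~\ref{thm:main} shows that such a non-monotone step is
necessary for any efficient error-free decoder above $\epsBP$. The theorem does
not address decoders that output bits they have not determined.

We have not optimized the constant $\kappa$. Natural next questions are the
extension to irregular ensembles, and whether nonlinear hidden variables can
give a superpolynomial saving over linear ones for any linear code.

\appendix
\subsection{Estimates in the product model}
\label{app:product}

\begin{proof}[Proof of Lemma~\ref{lem:removal}]
The statement is symmetric in its two variables. In both cases they are, in
some order, $P=c^{(\alpha)}$ and $Q=c^{(\alpha')}$, where $\alpha\le1/2$ and
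$\alpha-\alpha'\ge\theta/2$. Call a pair of values \emph{admissible} if it has
positive probability. For a law $\pi$ on admissible pairs, let $\Gamma$ be its
Kullback--Leibler divergence from the law of $(P,Q)$. Subscripts on $\Gamma$
denote the divergences of the corresponding marginals. We claim that, if $\pi$
minimizes $\Gamma$ among the laws on admissible pairs with its two marginals,
then
\begin{equation}
 \Gamma\le\frac{32}{\theta}\,(\Gamma_P+\Gamma_Q).
 \label{eq:bridge}
\end{equation}

Form a word $M$ by copying each coordinate from $P$ or from $Q$ according to an
independent fair coin. Do this both under $\pi$ and in the product model. In
the product model, $(P,M,Q)$ has the law of
$(c^{(\alpha)},c^{((\alpha+\alpha')/2)},c^{(\alpha')})$ and is a Markov chain.

We use the fact that contraction of divergence tensorizes. Suppose that the
reference law is a product, and that a channel acts independently on the
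coordinates. If it contracts the divergence from the reference by a factor
$\varrho$ in each coordinate, then it does so on the whole space. Indeed,
expand the output divergence by the chain rule. By convexity, conditioning on
the earlier inputs in place of the earlier outputs can only increase each term.

Given $P$, the channel from $Q_i$ to $M_i$ ignores its input with probability
$1/2$, so it contracts by $1/2$. Hence
\[
 \Gamma_{PM}\le\Gamma_P+\Gamma/2 .
\]
Given $Q$, only the coordinates with $Q_i\neq*$ are random. In such a
coordinate, $P_i$ is erased with reference probability
$\vartheta:=(\alpha-\alpha')/(1-\alpha')\in[\theta/2,1/2]$. The channel from
$P_i$ to $M_i$ halves the erasure probability. Let $\mathsf d$ be the binary
divergence, and put
\[
 \Delta(p):=\tfrac12\mathsf d(p\|\vartheta)-\mathsf d(p/2\|\vartheta/2).
\]
Then $\Delta(\vartheta)=\Delta'(\vartheta)=0$ and
$\Delta''(p)=1/\bigl(2(1-p)(2-p)\bigr)\ge1/4$. Since
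$\mathsf d(p\|\vartheta)\le(p-\vartheta)^2/\bigl(\vartheta(1-\vartheta)\bigr)$,
\[
 \Delta(p)\ge\frac{(p-\vartheta)^2}{8}\ge\frac{\theta}{32}\,\mathsf d(p\|\vartheta).
\]
Consequently,
\[
 \Gamma_{MQ}\le\Gamma_Q+\Bigl(\frac12-\frac{\theta}{32}\Bigr)\Gamma .
\]

Now keep the laws of $(P,M)$ and $(M,Q)$ obtained from $\pi$, but make $P$ and
$Q$ conditionally independent given $M$. The new pair is admissible, because
$P\preceq M\preceq Q$, and it has the same marginals as $\pi$. Since the
reference triple is also a Markov chain, the new triple has divergence
$\Gamma_{PM}+\Gamma_{MQ}-\Gamma_M$. Data processing and the minimality of $\pi$
give $\Gamma\le\Gamma_{PM}+\Gamma_{MQ}$. This proves \eqref{eq:bridge}.

Consider the bipartite graph of admissible pairs in $A\times D$, with vertices
weighted by their probabilities. Let $A_0\cup D_0$ be a vertex cover of minimum
weight $\chi$. We may assume that $\chi>0$. By the max-flow min-cut theorem,
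there is a measure of mass $\chi$ on the edges whose marginals are at most the
vertex weights. After normalization, both marginals have divergence at most
$\log(1/\chi)$. The minimizing law with these marginals is supported on
$A\times D$, so its divergence is at least $\log(1/\tau)$. Hence
\eqref{eq:bridge} gives $\chi\le\tau^{\theta/64}=\tau^{10\sigma}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:smoothing}]
We begin with a hypercontractive inequality for subsampling. Fix $1<q\le p$ and
$\lambda>0$. Let $\xi_1,\ldots,\xi_n$ be independent, with all atoms of
probability at least $\lambda$. Let $J$ be an independent set containing each
index independently with probability $\varsigma$. If $\varsigma$ is small
enough in terms of $p,q,\lambda$, then
\begin{equation}
 \bigl\|\E[g(\xi)\mid J,\xi_J]\bigr\|_p\le\|g(\xi)\|_q .
 \label{eq:subsample}
\end{equation}
For $n=1$, we may assume that $g\ge0$ and $\E g=1$, so that $g\le1/\lambda$.
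For each exponent $p>1$, the function $(z^p-1-p(z-1))/(z-1)^2$ extends to a
continuous positive function on $[0,1/\lambda]$. Hence, for a constant
$K=K(p,q,\lambda)$,
\[
 \E g^p\le1+K\Var g,\qquad \E g^q\ge1+K^{-1}\Var g .
\]
For $\varsigma\le K^{-2}$, this gives
$1-\varsigma+\varsigma\,\E g^p\le\E g^q\le\|g\|_q^p$, as required. The case of
general $n$ follows by induction from Minkowski's integral inequality, since
$q\le p$.

Given $Z$, the coordinates of $X$ are independent, with atoms of probability at
least $\theta/2$. The word $V$ can be generated by copying $X$ on an
independent random set of density $(\zeta-\eta)/(1-\eta)\le\zeta$, and copying
$Z$ elsewhere. By the Markov property and Jensen's inequality,
\eqref{eq:subsample} with $p=2$ and $q=1/(1-\sigma)$ gives
\eqref{eq:smooth-a}. This holds for all sufficiently small $\zeta$ and all
$\eta<\zeta$. Fix such a $\zeta$.

Given $Y$, the coordinates of $V$ are independent, with atoms of probability at
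least $\zeta\theta$. The word $Z$ can be generated by copying $V$ on an
independent random set of density $\eta/\zeta$, and copying $Y$ elsewhere. In
the same way, \eqref{eq:subsample} with $p=2j$ and $q=2$ gives
\eqref{eq:smooth-b} for sufficiently small $\eta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:density}]
If $\phi$ has degree at most $3d$, then Cauchy--Schwarz and \eqref{eq:moments}
give
\[
 \E[w\1_B\phi]\le\E[w\phi^2]^{1/2}=\|\phi\|_2 .
\]
Hence $\|\Pi_{3d}(w\1_B)\|_2\le1$, and so $\|\beta_s\|_2\le1$. By
\eqref{eq:decay}, the function
\[
 \omega:=(\Pi_{3d}-\Pi_d)\,\E[w\1_B\mid Z^s]
\]
satisfies $\|\omega\|_2\le\rho_0^d$ for a constant $\rho_0<1$.

Put $\phi:=g^i\beta_s$. It has degree at most $2d$, and $g^i\phi$ is a function
of $Z^s$ of degree at most $3d$. Therefore
\[
 \|\phi\|_2^2=\E[\beta_sg^i\phi]=\E[w\1_Bg^i\phi]-\E[\omega g^i\phi]
 \le\Bigl(\E[w\1_Bg^{2i}]^{1/2}+\|\omega g^i\|_2\Bigr)\|\phi\|_2 ,
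\]
where we again used \eqref{eq:moments}. Since $\Lambda_p\to1$ as
$p\downarrow2$, we can fix $p>2$ with $\Lambda_p^3\rho_0<1$. Let
$1/p+1/p'=1/2$. H\"older's inequality and \eqref{eq:hyper} give
\[
 \|\omega g^i\|_2\le\|\omega\|_p\|g\|_{ip'}^i
 \le(\Lambda_p^3\rho_0)^d\,\Lambda_{ip'}^{ik}.
\]
Taking the worst constants over $s$ and $i\le j$ proves the lemma.
\end{proof}

\subsection{Structure of the residual graph}
\label{app:graph}

We work in the bipartite configuration model and count incidences with
multiplicity. The probability that it is simple is bounded away from
zero~\cite{BS}. Events of probability $1-o(1)$ therefore transfer to $G_n$.
Throughout, $x$ and $y$ refer to the erasure probability $\epsilon_0$.

\begin{proof}[Proof of Lemma~\ref{lem:local}]
We may assume that $\delta_0<1/(2r)$, and we take $\delta_1<1/2$. A fixed set
$J$ of $\alpha m$ checks is paired with a uniformly random set of
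$\alpha\ell n$ variable half-edges. Number the half-edges at each variable, and
let $S_i$ be the set of variables whose $i$th half-edge is selected. The
symmetric difference of $S_1,\ldots,S_\ell$ is $\supp(h_J)$.

The selection is determined by this symmetric difference and any $\ell-1$ of
the sets. Given their sizes, omit one that maximizes $\hb(|S_i|/n)$. By
concavity, the number of selections with $\wt(h_J)\le\delta_1n$ is at most
\[
 (n+1)^\ell\exp\bigl\{n\hb(\delta_1)+n(\ell-1)\hb(\alpha)\bigr\}.
\]
Divide by $\binom{\ell n}{\alpha\ell n}$ and multiply by $\binom m{\alpha m}$.
The expected number of such sets $J$ is at most
\[
 n^{O(1)}\exp\bigl\{n\hb(\delta_1)-n(1-\ell/r)\hb(\alpha)\bigr\}.
\]
For small $\delta_1$, this is exponentially small, uniformly for
$\delta_0n\le|J|\le m-\delta_0n$.

It remains to consider $|J|>m-\delta_0n$. If $\ell$ is even, all checks sum to
zero, and we replace $J$ by its complement. If $\ell$ is odd, they sum to the
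all-one word, so $\wt(h_J)\ge n-r\delta_0n>\delta_1n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rigid}]
Let $M_2$ be the number of checks with exactly two incidences in $R$. We use
two known properties of the residual graph; see~\cite[Sec.~V]{MMU} and the
residual-stability appendix of~\cite{Zhu}. First,
\[
 \frac{2(\ell-1)M_2}{\ell|R|}\longrightarrow f_{\epsilon_0}'(x)<1
\]
in probability. Second, conditionally on $R$ and on the residual degree of each
check, the residual half-edges are paired uniformly. Fix
$\mu\in(f'_{\epsilon_0}(x),1)$. Condition on data for which the displayed ratio
is at most $\mu$ and $|R|\ge\PBP(\epsilon_0)n/2$.

Let $1\le k\le r\delta_0n$ and $\alpha:=k/(\ell|R|)$. Every check of $F_R$ has
residual degree at least two. For $0<s\le1$, the number of sets
$J\subseteq F_R$ with $k$ residual half-edges is therefore at most
\[
 s^{-k}\exp\{M_2s^2+ms^3\}.
\]
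Each is paired with a uniformly random $k$-subset of the $\ell|R|$ half-edges
of $R$. Let $p_0(z)$ and $p_1(z)$ be the even and odd parts of $(1+z)^\ell$.
For $0<z\le1$, the number of $k$-subsets that meet at most one variable an odd
number of times is at most
\[
 z^{-k}\bigl(1+|R|p_1(z)\bigr)p_0(z)^{|R|}
 \le z^{-k}\bigl(1+2^\ell|R|z\bigr)
 \exp\Bigl\{|R|\tbinom\ell2z^2+2^\ell|R|z^4\Bigr\}.
\]
Choose $s^2=(\ell-1)\alpha/\mu$ and $z^2=\alpha/(\ell-1)$. Then
$sz=\alpha/\sqrt\mu$. Each quadratic term in the exponents is at most $k/2$,
and the higher terms are $O(k\sqrt\alpha)$. Also,
\[
 \binom{\ell|R|}{k}\ge\frac1{3\sqrt k}\Bigl(\frac{e(1-\alpha)}{\alpha}\Bigr)^k .
\]
Hence the expected number of sets $J$ with $k$ residual half-edges and
$|\supp(h_J)\cap R|\le1$ is at most
\[
 O(k\sqrt n)\,\bigl(\sqrt\mu+O(\sqrt\alpha)\bigr)^k .
\]
For small $\delta_0$, the base is bounded away from one. Since $|J|\le k$,
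summing over $k$ shows that the conditional expectation of $|F_2|$ is
$O(\sqrt n)$. Markov's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dualpeel}]
The set still erased after a fixed number of BP iterations is a local function
of the graph and the erasures, and it contains $R$. By density evolution, its
limiting normalized size approaches that of $R$ as the number of iterations
grows. Hence the graph, with $R$ marked, converges locally in probability to
the $(\ell,r)$-regular tree marked by the limit of BP. Remaining after $T$
rounds is a local property of the marked graph. It therefore suffices to show
that, on the tree, the probability that a root check remains after $T$ rounds
tends to zero.

Consider the limiting BP messages. An upward variable-to-check message is an
erasure with probability $x$, and an upward check-to-variable message is an
erasure with probability $y$. If a check receives erasures from two neighbors,
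both belong to $R$. Thus a check in $F_0$ receives at most one erasure.

Call a non-root check \emph{$0$-persistent} if at most one of its $r-1$
children sends it an erasure. Call it \emph{$(T+1)$-persistent} if it is
$0$-persistent and each of its children has a $T$-persistent child. These
events decrease with $T$ and depend only on the subtree below the check. By
induction, a non-root check that remains after $T$ rounds is $T$-persistent. If
the root remains after $T+1$ rounds, it has a $T$-persistent grandchild. So it
is enough to prove that the probability $\pi_T$ of being $T$-persistent tends
to zero.

Write $\pi_T=\pi_T'+\pi_T''$, where $\pi_T'$ is the contribution of checks that
send an erasure upward. A $(T+1)$-persistent check of this kind has exactly one
child sending an erasure. That child is erased, all its own children send
erasures, and one of them is $T$-persistent. Hence
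\[
 \pi_{T+1}'\le(r-1)(1-x)^{r-2}\,\epsilon_0(\ell-1)y^{\ell-2}\,\pi_T'
 =f'_{\epsilon_0}(x)\,\pi_T',
\]
and $\pi_T'\to0$. We also have $\pi_T''\le1-y$ and
$\pi_{T+1}\le[1-(1-\pi_T)^{\ell-1}]^{r-1}$. The limit $\pi$ of $\pi_T$
therefore satisfies
\[
 \pi\le1-y,\qquad \pi\le\bigl[1-(1-\pi)^{\ell-1}\bigr]^{r-1}.
\]
Put $z:=(1-\pi)^{\ell-1}$. The first inequality gives $z\ge y^{\ell-1}\ge x$.
The second gives $\mathsf e(z)\ge1$, where
\[
 \mathsf e(z):=\frac{z}{[1-(1-z)^{r-1}]^{\ell-1}} .
\]
For $0<z<1$,
\[
 z\,\frac{d}{dz}\log\mathsf e(z)
 =1-\frac{(\ell-1)(r-1)}{\sum_{i=0}^{r-2}(1-z)^{-i}} .
\]
The right-hand side increases with $z$ and equals $1-f'_{\epsilon_0}(x)>0$ at
$z=x$. Thus $\mathsf e$ is strictly increasing on $[x,1]$. Since
$\mathsf e(1)=1$, we must have $z=1$, and hence $\pi=0$.
\end{proof}

\end{document}
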